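\documentclass[letterpaper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathrm{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Bx}{\mathrm{Box}}
\newcommand{\Tc}{\mathcal{T}}

\title{Nearly-optimal approximation of the planar Earth-Mover Distance\\ from polylogarithmically many measurements}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
How well can the Earth-Mover Distance (EMD) over the grid $[\Delta]^2$ be approximated from $\log^{O(1)}\Delta$ linear measurements? The best known factor has been essentially $\log\Delta$ since the quadtree embeddings of 2002--2003, and no embedding into $\ell_1$ does better. We show that the right exponent is $1/2$. For every $\delta>0$ we give a linear sketch of polylogarithmic size, and a one-pass streaming algorithm with polylogarithmic space, with approximation $O(\log^{1/2+\delta}\Delta)$. Conversely, we prove that every linear sketch of polylogarithmic size has approximation at least $\log^{1/2-o(1)}\Delta$. In particular, such sketches cannot achieve a constant factor, which answers a question of Indyk (2006) for linear sketches.
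\end{abstract}

\section{Introduction}

Linear sketching asks when the norm of a high-dimensional vector can be estimated from a few linear measurements. Such sketches underlie most algorithms for dynamic data streams. They are also a tool for sparse recovery: Backurs, Indyk, Price, Razenshteyn and Woodruff~\cite{BIPRW} showed that a sketch for any norm yields a recovery scheme with essentially the same approximation factor.

Their main example is the Earth-Mover Distance (EMD) norm $\|f\|$ of a function $f:[\Delta]^2\to\R$ with sum zero. This is the least cost of transporting the positive part of $f$ to its negative part. A \emph{linear sketch} with $m$ measurements and approximation $D$ is a distribution over real $m\times\Delta^2$ matrices $S$ with the following property:
\begin{quote}
There is an estimator that, for any $f$ with sum zero, given $S$ and $Sf$, outputs a number between $\|f\|$ and $D\|f\|$ with probability at least $2/3$.
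\end{quote}
A randomly shifted quadtree embeds EMD into $\ell_1$ and gives $D=O(\log\Delta)$~\cite{Cha,IT,Ind04}. Indyk asked whether polylogarithmic space suffices for a constant factor~\cite[Question~7]{IITK}. Andoni, Do Ba, Indyk and Woodruff~\cite{ADIW} obtained $D=O(1/\eps)$ with size $\Delta^\eps$ (see also~\cite{VZ}). At polylogarithmic size, this trade-off saves at most a factor of order $\log\log\Delta$ over the quadtree. The sketch of~\cite{BIPRW} achieves $D=O(\log k)$ when one of the two compared distributions is $k$-sparse, which is again $O(\log\Delta)$ in general.

On the negative side, Naor and Schechtman~\cite{NS} proved that embedding EMD into $\ell_1$ requires distortion $\Omega(\sqrt{\log\Delta})$. Gartland and Ostrovskii~\cite{GO} recently raised this to the optimal $\Omega(\log\Delta)$. Andoni, Krauthgamer and Razenshteyn~\cite{AKR} showed that the size and the approximation of a sketch cannot both be constant. For polylogarithmic size, these results leave open every factor from a constant to about $\log\Delta$.

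\subsection{Our results}

Our first result improves the approximation almost quadratically, with no assumption on the input.

\begin{theorem}\label{t:upper}
For every fixed integer $r\ge1$, EMD over $[\Delta]^2$ has a linear sketch with $\log^{O(1)}\Delta$ measurements and approximation $O(\log^{1/2+1/(2r)}\Delta)$. The implicit constants depend only on $r$.

The same approximation can be achieved in one pass, with $\log^{O(1)}(N\Delta)$ bits of space, over a stream of $N$ insertions and deletions that defines two multisets of equal size in $[\Delta]^2$.
\end{theorem}

\paragraph{Lower bound.} Our second result shows that the exponent $1/2$ cannot be improved.

\begin{theorem}\label{t:lower}
There is an absolute constant $C$ such that, for $\Delta\ge16$, every linear sketch for EMD over $[\Delta]^2$ with $m\ge1$ measurements has approximation
\[
D\ \ge\ \frac{\sqrt{\log\Delta}}{2^{C\sqrt{u\log u}}},\qquad\text{where } u=\log(m\log\Delta).
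\]
\end{theorem}

\begin{corollary}
Fix $0<\delta\le1/2$. Approximation $O(\log^{1/2+\delta}\Delta)$ is possible with $\log^{O(1)}\Delta$ measurements. Approximation $O(\log^{1/2-\delta}\Delta)$ requires $(\log\Delta)^{\Omega(\log\log\Delta/\log\log\log\Delta)}$ measurements.
\end{corollary}

\begin{figure}[h]
\begin{center}
\begin{tabular}{|c|c|c|}
\hline
Reference & Sketch length $m$ & Approximation factor\\ \hline
\cite{Cha,IT,Ind06} & $O(1)$ & $O(\log\Delta)$\\
\cite{ADIW} & $\Delta^\eps$ & $O(1/\eps)$\\
\cite{AKR}, lower bound & $O(1)$ & $\omega(1)$\\ \hline
Theorem~\ref{t:upper} & $\log^{O(1)}\Delta$ & $O(\log^{1/2+\delta}\Delta)$\\
Theorem~\ref{t:lower}, lower bound & $\log^{O(1)}\Delta$ & $\log^{1/2-o(1)}\Delta$\\ \hline
\end{tabular}
\caption{Sketches for the planar EMD on general inputs.}
\end{center}
\end{figure}

Theorem~\ref{t:lower} also holds when the estimator receives the sketches of two probability distributions, as in~\cite{BIPRW}. Every distribution on a grid with $k$ points is $k$-sparse. So with $\log^{O(1)}k$ measurements, the factor $O(\log k)$ of that paper cannot be lowered below $\log^{1/2-o(1)}k$.

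The lower bound concerns real linear measurements of real inputs. We do not prove it for nonlinear sketches or for arbitrary streaming algorithms. In the upper bound we make no attempt to optimize the update time.

\subsection{Our techniques and related work}

Like the earlier sketches~\cite{IT,Ind07,ADIW}, our upper bound splits the problem into local instances along a randomly shifted tree of grids. Adding up their costs loses $\log\Delta$, because one piece of an optimal flow $v$ can be charged at every scale. We let each local instance subtract a flow of the form $\theta w$. Here $w$ is a measure computed from the input and $\theta\in\R^2$ is a label, and we charge only for \emph{changing} the label between scales. The natural labels $v(Q)/w(Q)$, indexed by the cells $Q$, form a martingale. An entropy argument bounds their total movement over $n$ scales by about $\sqrt n$ rather than $n$. Grouping the scales into a hierarchy of depth $r$ turns the best labeling into $r$ nested sums. We sketch these by a variant of precision sampling~\cite{AKO}. Nested sampling was used for high-dimensional EMD in~\cite{CJLW}.

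For the lower bound we use vertical flows that concentrate on smaller and smaller rectangles. When the flow moves to half of the height of a rectangle, its value appears in the input. When it moves to a subset of thin columns, nothing appears. The input is cheap if the values that appear come from a martingale. This geometry goes back to Ornstein's non-inequality~\cite{Orn}, and to the description of transportation cost on diamond graphs by Haar functions~\cite{DKO}. We compare a random walk of $K$ steps with the same walk offset by $1$ at odd times. Their costs are about $\sqrt K$ and $K$.

Two further ideas make these inputs indistinguishable. First, we randomize the rate at which the flow concentrates. A small sketch can then observe only a few scales along any one path of the tree. Second, we let the walk itself decide at which times its value appears. The resulting selection bias cancels the offset for any observer of few scales. The construction is in the spirit of the processes of Hoover and Keisler~\cite{HK} that agree up to a given rank (see also~\cite{BBP}). Masking a linear sketch by Gaussian noise is a standard device, used for example in~\cite{ANPW}.

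\section{Preliminaries}

Logarithms are binary and $L=\log\Delta$. We may assume that $\Delta$ is large. For $\theta\in\R^2$, $|\theta|$ denotes the $\ell_1$ norm.

\paragraph{EMD.} Distances in the plane are measured in $\ell_1$. For $\phi:\Z^2\to\R$ put $\partial_i\phi(y)=\phi(y+e_i)-\phi(y)$ and $\nabla\phi=(\partial_1\phi,\partial_2\phi)$. A \emph{flow} for $f$ is a finitely supported $v:\Z^2\to\R^2$ with $\langle f,\phi\rangle=\sum_yv(y)\cdot\nabla\phi(y)$ for all $\phi$. By linear programming duality,
\[
\|f\|=\min\{\|v\|_1: v\text{ is a flow for }f\}=\max\{\langle f,\phi\rangle:\|\nabla\phi\|_\infty\le1\}.
\]
Some optimal flow uses only edges of $[\Delta]^2$, and some optimal $\phi$ satisfies $|\phi|\le2\Delta$.

\paragraph{Sketches for $\ell_1$.} The $\ell_1$ norm can be estimated within a factor $1\pm\eps$, with probability $2/3$, from $O(\eps^{-2})$ linear measurements~\cite{Ind06}. For integer streams the space is polynomial in $1/\eps$ and in the logarithms of the dimension, the stream length and the update sizes. As usual, the median of $O(\log(1/p))$ repetitions fails with probability at most $p$.

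\section{Upper Bound on Measurement Complexity}\label{s:upper}

\subsection{The estimator}

In this section constants may depend on $r$. Let $B=\lceil L\rceil$, let $b$ be the least integer with $B^{b^r}\ge8\Delta$, and put $n=b^r$. Then $b=O(L^{1/r})$ and $n\log B=O(L)$. Let $s_t=B^{t+1}$ for $-1\le t\le n$, and $s_{-2}=1$.

Choose a uniformly random shift in $\{0,\dots,s_n-1\}^2$. The lattice of level $t$ is $s_t\Z^2$ translated by this shift. It cuts $\Z^2$ into half-open squares, the \emph{cells} of level $t$. The at most four cells of level $n$ that meet $[\Delta]^2$ are the \emph{roots}. We consider only cells inside the roots.

Let $I_t\phi=\sum_x\phi(x)h_{t,x}$ be the bilinear interpolation of $\phi$ from the lattice of level $t$, where the $h_{t,x}$ are the usual hat functions. Then $I_{-1}$ is the identity, $I_sI_t=I_{\max(s,t)}$, and $\|\nabla I_t\phi\|_\infty\le\|\nabla\phi\|_\infty$. For $1\le t\le n$ put
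\[
\Psi_t=\{\psi: I_{t-2}\psi=\psi,\ \ I_{t-1}\psi=0,\ \ \|\nabla\psi\|_\infty\le1\}.
\]
Every $\psi\in\Psi_t$ satisfies $|\psi|\le s_{t-1}$, and each $\partial_i\psi$ varies by at most $2/B$ on a cell of level $t-3$.

For a cell $Q$ of level $t\in[n]$, define a vector $F_Q$, indexed by the $(B^2+1)^2$ lattice points of level $t-2$ in the closure of $Q$. From these vectors define a measure $w$:
\[
F_Q(x)=s_{t-1}\sum_{y\in Q}f(y)h_{t-2,x}(y),\qquad
w(y)=\sum_{Q\ni y}\frac{\|F_Q\|_1}{|Q|},\qquad W=\sum_yw(y).
\]
The \emph{loss} of a label $\theta\in\R^2$ at $Q$ is
\[
\ell_Q(\theta)=\max_{\psi\in\Psi_t}\ \sum_{y\in Q}\bigl(f(y)\psi(y)-w(y)\,\theta\cdot\nabla\psi(y)\bigr).
\]
It is $w(Q)$-Lipschitz in $\theta$, and $\ell_Q(0)\le\|F_Q\|_1$.

Let $\Theta$ be the grid of mesh $1/(n^2B)$ in $[-1,1]^2$. Put $V_0(Q,\theta)=\ell_Q(\theta)$. For $1\le j\le r$ and a cell $Q$ whose level $t\in[n]$ is divisible by $b^j$, put
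\begin{equation}\label{e:dp}
V_j(Q,\theta)=\sum_{i=0}^{b-1}\ \sum_{\substack{R\subseteq Q\\ \text{of level }t-ib^{j-1}}}\ \min_{\theta'\in\Theta}\bigl(w(R)|\theta-\theta'|+V_{j-1}(R,\theta')\bigr).
\end{equation}
We will sketch $V=\sum_{\text{roots }Q}V_r(Q,0)$.

Unrolling~\eqref{e:dp} expresses $V$ as a minimum over labelings of the pairs $(j,Q)$ by elements of $\Theta$, where the pairs $(r,\text{root})$ have label $0$. For a point $y$, the pairs with $y\in Q$ form a complete $b$-ary tree of depth $r$. Its leaves are the $n$ cells containing $y$, in order of level. Let $\mathrm{len}(y)$ be the sum of the distances between adjacent labels in this tree, and let $\theta_Q$ be the label of $(0,Q)$. The cost of the labeling is
\begin{equation}\label{e:cost}
\sum_Q\ell_Q(\theta_Q)+\sum_yw(y)\,\mathrm{len}(y).
\end{equation}

\subsection{The approximation factor}

\begin{lemma}\label{l:sound}
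For every shift, $\|f\|\le4V$.
\end{lemma}
\begin{proof}
Take an optimal $\phi$ with $|\phi|\le2\Delta$. Since $s_{n-1}\ge8\Delta$, we have $\|\nabla I_{n-1}\phi\|_\infty\le1/2$, and so $\langle f,\phi-I_{n-1}\phi\rangle\ge\|f\|/2$. Write $\phi-I_{n-1}\phi=\sum_{t=1}^n\psi_t$, where $\psi_t=I_{t-2}\phi-I_{t-1}\phi\in2\Psi_t$.

Fix a labeling, and let $\theta_t(y)=\theta_Q$ for the cell $Q\ni y$ of level $t$. By the definition of the loss,
\[
\|f\|/2\le2\sum_Q\ell_Q(\theta_Q)+\sum_yw(y)\sum_{t=1}^n\theta_t(y)\cdot\nabla\psi_t(y).
\]
Summation by parts bounds the inner sum by $|\theta_1(y)|+\sum_{t<n}|\theta_{t+1}(y)-\theta_t(y)|+|\theta_n(y)|$. This is the length of a tour from the root label $0$ through the leaf labels in order and back. It is therefore at most $2\,\mathrm{len}(y)$.
\end{proof}

\begin{lemma}\label{l:complete}
Over the random shift, $\E W\le3nB\|f\|$ and $\E V=O(\sqrt{bL})\,\|f\|$.
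\end{lemma}
\begin{proof}
Let $v$ be an optimal flow. Write $v(Q)=\sum_{y\in Q}v(y)$ and $|v|(Q)=\sum_{y\in Q}|v(y)|$.

\paragraph{Boundary terms.} Let $c_t$ be the total absolute flow on edges that join different cells of level $t$. Then $\E c_t=\|f\|/s_t$. For any functions $\psi_Q$ bounded by $s_{t-1}$, applying the definition of a flow to $\psi_Q1_Q$ gives
\begin{equation}\label{e:bdry}
\sum_{Q\text{ of level }t}\Bigl|\sum_{y\in Q}\bigl(f(y)\psi_Q(y)-v(y)\cdot\nabla\psi_Q(y)\bigr)\Bigr|\le2s_{t-1}c_t .
\end{equation}
The right side has expectation $2\|f\|/B$. Take $\psi_Q=s_{t-1}\sum_x\mathrm{sign}(F_Q(x))h_{t-2,x}$, whose gradient is bounded by $2B$. This shows $\E\sum_Q\|F_Q\|_1\le3B\|f\|$ on each level, and proves the first claim.

\paragraph{The labeling.} Call a cell of level in $[n]$ \emph{bad} if it is contained in a cell $Q$ with $|v|(Q)\ge w(Q)$, and \emph{good} otherwise. Summing over the maximal bad cells shows that the union of the bad cells has $w$-measure at most $\|f\|$.

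Put $\theta_Q=v(Q)/w(Q)$ for good cells and $\theta_Q=0$ for bad cells, so that $|\theta_Q|\le1$. Give each pair $(j,Q)$ with $j<r$ the label $\theta_Q$. Rounding these labels to $\Theta$ changes~\eqref{e:cost} by $O(W/(nB))$, which has expectation $O(\|f\|)$. So we may work with the unrounded labels.

\paragraph{An entropy bound.} For $-2\le s\le t$ let
\[
G_{t,s}=\sum_{\text{good }Q\text{ of level }t}\ \ \sum_{R\subseteq Q\text{ of level }s}|v(R)-\theta_Qw(R)|.
\]
Put $a=1/(nB)$. Define a convex function $\Phi$ on $[0,\infty)$ by $\Phi(0)=\Phi'(0)=0$, with $\Phi''(x)=1/(x+a)$ for $x<2$ and $\Phi''(x)=0$ for $x>2$. Then $0\le\Phi(x)\le x\ln(1+2/a)$. For $0\le x\le1$ and $x'\ge0$,
\begin{equation}\label{e:breg}
\Phi(x')-\Phi(x)-\Phi'(x)(x'-x)\ge\frac{(x'-x)^2}{12(x+x'+a)}.
\end{equation}
For $x'\le2$ this follows from Taylor's formula. For $x'>2$ the left side is at least $\int_1^2(x'-y)\,dy/3\ge x'/12$.

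Let $\nu$ range over the positive and negative parts of the two coordinates of $v$. Put $x_Q=\nu(Q)/w(Q)$ and
\[
H_t=\sum_\nu\ \sum_{Q\text{ of level }t}w(Q)\Phi(x_Q).
\]
(If $w$ vanishes somewhere, add a constant to it and let the constant tend to zero.) We have $0\le H_t=O(\log B)\|f\|$. The difference $H_s-H_t$ is the sum, over $\nu$ and all pairs $R\subseteq Q$ of levels $s$ and $t$, of $w(R)$ times the left side of~\eqref{e:breg} at $(x,x')=(x_Q,x_R)$. All these terms are non-negative, and $x_Q\le1$ for good $Q$. Cauchy--Schwarz therefore gives
\begin{equation}\label{e:ent}
G_{t,s}\le\sqrt{12\,U\,(H_s-H_t)},\qquad\text{where } U=2\|f\|+4aW .
\end{equation}
Note that $\E U=O(\|f\|)$.

\paragraph{The losses.} Bad cells have total loss at most $\sum_{Q\text{ bad}}\|F_Q\|_1\le\|f\|$. For the good cells of level $t$, apply~\eqref{e:bdry}, and then replace $\nabla\psi$ on each cell of level $t-3$ by one of its values there. Since $|\theta_Q|w(Q)\le|v|(Q)$, their total loss is at most
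\[
G_{t,t-3}+4\|f\|/B+2s_{t-1}c_t .
\]
Sum over $t$, using~\eqref{e:ent} and Cauchy--Schwarz. As $n=O(B)$, the expected total is $O(\sqrt{n\log B})\|f\|$.

\paragraph{The movement.} Edges leaving the root labels cost at most $b\|f\|$ in total. The tree of a point $y$ has at most $rb$ edges from a good cell to a bad one. Each has length at most $1$, and there are none unless $y$ lies in a bad cell. These edges cost at most $rb\|f\|$.

Consider the remaining edges from pairs $(j,\cdot)$ to pairs $(j-1,\cdot)$. They cost at most $\sum_t\sum_{i<b}G_{t,t-ib^{j-1}}$, where $t$ runs over the $n/b^j$ multiples of $b^j$. By~\eqref{e:ent} this is at most
\[
b\sum_t\sqrt{12\,U(H_{t-b^j}-H_t)}\le b\sqrt{12\,UH_0\,n/b^j}.
\]
Since $j\ge1$, the expectation is $O(\sqrt{bn\log B})\|f\|$. Summing over $j$ and using $b\le n$ and $n\log B=O(L)$ completes the proof.
\end{proof}

\subsection{Sketching the estimator}

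Call a real function $F$ of a vector $z$ \emph{$\Lambda$-regular} if it is $\Lambda$-Lipschitz with respect to $\ell_1$ and $F(cz)=cF(z)$ for all $c\ge0$. Let $m_F(\eps)$ be the number of linear measurements needed to estimate $F(z)$ within $\eps\|z\|_1$ with probability $2/3$. The following lemma is proved in Appendix~\ref{s:proofs}.

\begin{lemma}\label{l:sum}
Let $F$ be $\Lambda$-regular, $\Lambda\ge1$, and let $F^\Sigma(z_1,\dots,z_p)=\sum_iF(z_i)$. For $0<\eps\le1/2$ there is $P=(\Lambda\log(2p)/\eps)^{O(1)}$ such that $m_{F^\Sigma}(\eps)\le P\,(1+m_F(1/P))$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{t:upper}]
Let $z(y)$ be the concatenation of the $n$ vectors $F_Q/|Q|$ with $Q\ni y$. Then $z$ is a linear image of $f$ of dimension $\Delta^{O(1)}$. We have $w(y)=\|z(y)\|_1$, and each coordinate of $F_Q$ is a sum of coordinates of $z|_Q$. Use these two formulas to define $w$ and $F_Q$, and hence $\ell_Q$ and $V_j$, for an arbitrary vector $z$. By induction on $j$, $V_j(Q,\theta)$ is an $O(b^j)$-regular function of $z|_Q$. Up to translation, it is the same function for all cells of a given level.

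We claim that it can be estimated within $\eps\|z|_Q\|_1$ from $(L/\eps)^{O(1)}$ measurements. The loss $\ell_Q(\theta)$ is determined by $F_Q$ and by the $O(B^4)$ numbers $\sum_{y\in Q}w(y)(\partial_ih_{t-2,x}(y))^\pm$. We measure $F_Q$ exactly. Each of the other numbers is the $\ell_1$ norm of a linear image of $z|_Q$, and relative error $\eps/B^6$ in these suffices. This settles $j=0$.

For $j\ge1$, the minimum in~\eqref{e:dp} is a regular function of $z|_R$. It can be estimated from one $\ell_1$ norm and $|\Theta|$ values of $V_{j-1}$. Applying Lemma~\ref{l:sum} to each of the $b$ inner sums proves the claim.

By Lemma~\ref{l:complete} and Markov's inequality, with probability $0.9$ we have both $V=O(\sqrt{bL})\|f\|$ and $\|z\|_1=W\le60nB\|f\|$. Take $\eps=1/(480nB)$ and amplify the success probability to $0.9$. We obtain $V$ within $\|f\|/8$. By Lemma~\ref{l:sound}, eight times this estimate lies between $\|f\|$ and $O(\sqrt{bL})\|f\|$. The streaming implementation is in Appendix~\ref{s:proofs}.
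\end{proof}

\section{Lower Bound on Measurement Complexity}\label{s:lower}

We construct two distributions of inputs, called \emph{world $0$} and \emph{world $1$}, whose norms are far apart and whose sketches are statistically close. The notation of Section~\ref{s:upper} is no longer in force. With $u=\log(mL)$ and a large absolute constant $C_1$, set
\[
j=\bigl\lceil\sqrt{u/\log u}\,\bigr\rceil,\qquad k=4j,\qquad\Gamma=u^6,\qquad\gamma=2^{C_1\sqrt{u\log u}}.
\]
Let $B$ be the least power of $16$ above $2^{40u\gamma}$. Let $K=2^M$ be the largest power of two with $B^{2K+1}<\Delta$, and put $\eta=1/(1000M(k+1))$.

Both $\Gamma^{k+1}$ and $\log B$ are $2^{O(\sqrt{u\log u})}$. Since $D\ge1$, the theorem is trivial unless $\Gamma^{k+1}\le L$ and $B^5<\Delta$, which we assume. Then $2\le K\le L$, $M\le u$ and $K=\Omega(L/\log B)$.

\subsection{A censored random walk}

Time runs over $0,\dots,K-1$. Let $o_t$ be $1$ for odd $t$ and $0$ for even $t$. For $t\ge1$ let $d(t)$ be the largest power of two dividing $t$. There is a \emph{gate} at each time $t\ge1$, which \emph{guards} the times in $[t,t+d(t))$. The guards of a time $t$ are the nonzero numbers obtained from $t$ by clearing an initial segment, possibly empty, of its low-order bits. There are at most $M$ of them.

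Index the coordinates of $\R^{k+1}$ by $0,\dots,k$. Let $\one$ be the all-ones vector and let $J(x_0,\dots,x_k)=(x_1,\dots,x_k,0)$. The steps $\xi_1,\dots,\xi_{K-1}$ of the walk are independent, and $\xi_t$ is uniform in
\[
\Bx_t=\bigl\{x\in\R^{k+1}:\ |x_i|\le\Gamma^{k+1-i}\sqrt{d(t)}\ \text{ for all }i\bigr\}.
\]
Put
\[
X_t=\sum_{s\le t}\xi_{s,0},\qquad A_t(\xi)=\sum_{t-d(t)<s<t}\xi_s .
\]
In world $\omega\in\{0,1\}$, gate $t$ is \emph{open} if
\begin{equation}\label{e:gate}
\xi_t+JA_t(\xi)+\omega o_t\one\in(1-\eta)\Bx_t .
\end{equation}
A time $t$ is \emph{visible} if all its guards are open. Its \emph{reading} is $Y_t=X_t+\omega o_t$.

We record some estimates. Both $|X_t|$ and $|Y_t|$ are at most $L^3$, and $\E|X_t|\le\Gamma^{k+1}\sqrt{MK}$. Since $\sum_{t-d(t)<s<t}d(s)\le Md(t)/2$, Hoeffding's inequality gives
\begin{equation}\label{e:beta}
\Pr\bigl[JA_t(\xi)\notin\tfrac\eta2\Bx_t\bigr]\le2k\exp\bigl(-\eta^2\Gamma^2/(4M)\bigr)\le\beta:=2^{-u^3}.
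\end{equation}
Also $\one\in\frac\eta2\Bx_t$. Hence, in either world, a gate is closed with probability at most $(k+1)\eta+\beta$. Each time is therefore visible with probability at least $1-1/500$.

The next claim shows that a small translation of the steps turns world $0$ into world $1$ at any $k$ given times.

\begin{claim}\label{c:shift}
Let $G$ be a set of gates, each of which guards one of at most $k$ given times. Define $c=c^G$ recursively by $c_t=-JA_t(c)-o_t\one$ for $t\in G$, and $c_t=0$ otherwise. Then:
\begin{enumerate}
\item[(a)] $JA_t(c)\in\frac\eta2\Bx_t$ for every $t$;
\item[(b)] if all guards of $t$ belong to $G$, then $\sum_{s\le t}c_{s,0}=-o_t$.
\end{enumerate}
\end{claim}
\begin{proof}
Let $E_g=A_g(c)+c_g$. For odd $g$, $E_g$ is $-\one$ if $g\in G$ and $0$ otherwise. For even $g$, $E_g$ is $(1-J)A_g(c)$ if $g\in G$ and $A_g(c)$ otherwise, and
\[
A_g(c)=E_{g-d(g)/2}+E_{g-d(g)/4}+\dots+E_{g-1}.
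\]
By induction, $E_g$ is a sum of terms $-(1-J)^n\one$, one for each odd $s\in G$ in $(g-d(g),g]$. Here $n$ is the number of even gates $g'\in G$ with $g'\le g$ and $g'-d(g')<s<g'$. These gates guard the right siblings of distinct dyadic intervals containing $s$, and these siblings are disjoint. So $n\le k$. An odd gate guards only itself, so there are at most $k$ terms.

Now $(1-J)\one$ is the last unit vector. So for $n\ge1$, coordinate $i$ of $(1-J)^n\one$ is $\pm\binom{n-1}{k-i}$. For all $0\le n\le k$ this coordinate is at most $k^{k-i}$ in absolute value. Hence coordinate $i$ of $JA_t(c)$ is at most $k^{k-i}\le\frac\eta2\Gamma^{k+1-i}$ in absolute value, which gives (a).

Moreover, coordinate $0$ of $(1-J)^n\one$ vanishes for $1\le n\le k$. So $E_{g,0}=0$ for every even $g\in G$. The sum $\sum_{s\le t}c_s$ equals the sum of $E_g$ over the guards $g$ of $t$, and $t$ has an odd guard exactly when $t$ is odd. This gives (b).
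\end{proof}

Now run the walk on a rooted tree $\Tc$ of depth less than $K$. Each node of depth $t\ge1$ draws an independent step from $\Bx_t$. Its gate, visibility and reading are computed along the path from the root. Some nodes are \emph{marked}. The \emph{output} lists the visible marked nodes and their readings.

\begin{lemma}\label{l:walk}
Suppose that all leaves and all branching nodes of $\Tc$ are marked, and that every root-to-leaf path has at most $k$ marked nodes. Then the outputs in the two worlds have total variation distance at most $3^{kM}|\Tc|\beta$.
\end{lemma}
\begin{proof}
Call the gate of a node \emph{relevant} if it guards the depth of some marked node in its subtree. The other gates do not affect the output. A relevant gate on a root-to-leaf path guards the depth of a marked node \emph{on that path}. Indeed, if the marked node it guards is off the path, then it also guards the branching node at which the two paths separate. So a path has at most $kM$ relevant gates, and Claim~\ref{c:shift} applies to every set of them.

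Let $v$ be a node of depth $t$, let $x=(x_1,\dots,x_t)$ be arbitrary vectors, and let $O$ be a set of relevant gates on the path to $v$. Let $P_\omega(v,x,O)$ be the law of the output on the subtree of $v$ under the following convention. The steps on the path are $x$, the relevant gates on the path are declared open exactly if they are in $O$, and later gates obey~\eqref{e:gate}. Put
\[
e(v)=\max_{O\subseteq G}\ \E_x\bigl\|P_0(v,x,O)-P_1(v,x+c^G,O)\bigr\|_1 .
\]
Here $G$ ranges over the sets of relevant gates on the path, and $x$ is uniform in $\prod_{s\le t}\Bx_s$.

Fix $O\subseteq G$. By Claim~\ref{c:shift}(b), the output at $v$ itself is the same in both laws. The subtrees of the children are independent, so it is enough to add up their distances. A child $v'$ with an irrelevant gate contributes at most $e(v')$.

Suppose that the gate of $v'$ is relevant. Let $G'=G\cup\{t+1\}$ and $O'=O\cup\{t+1\}$. Put $x^0=x$ and $x^1=x+c^G$, and let $Z_\omega\subseteq\R^{k+1}$ be the set of steps that open this gate in world $\omega$ after $x^\omega$. By~\eqref{e:gate}, $Z_1=Z_0+c^{G'}_{t+1}$. By~\eqref{e:beta} and Claim~\ref{c:shift}(a), both sets lie in $\Bx_{t+1}$ except with probability $\beta$ over $x$. In that case, with $d\xi$ normalized on $\Bx_{t+1}$, the law of the output on the subtree of $v'$ is
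\[
\int_{\Bx_{t+1}}P_\omega(v',(x^\omega,\xi),O)\,d\xi
+\int_{Z_\omega}P_\omega(v',(x^\omega,\xi),O')\,d\xi
-\int_{Z_\omega}P_\omega(v',(x^\omega,\xi),O)\,d\xi .
\]
Compare the first integrals in the two worlds directly, using the set $G$. Compare the other two after translating $\xi$ by $c^{G'}_{t+1}$, using the set $G'$. Each of the three comparisons costs at most $e(v')$ on average over $x$. So $v'$ contributes at most $3e(v')+2\beta$.

Iterating gives $e(\text{root})\le2\cdot3^{kM}|\Tc|\beta$.
\end{proof}

\subsection{The hard inputs}

\paragraph{Cells and columns.} A \emph{cell} of depth $t\in\{0,\dots,K-1\}$ is a rectangle of grid points of height $b_t=B^{2(K-t)}$ and width $Bb_t$. There is one cell of depth $0$, placed in the lower left corner of $[\Delta]^2$. Let $N$ be its number of points. For $t\ge1$, each cell of depth $t-1$ is cut by vertical lines into $B^2$ equal \emph{columns} of depth $t$. Each of these is cut by horizontal lines into $B^2$ cells of depth $t$. Let $H_R$ be $1$ on the upper half of a cell $R$, $-1$ on its lower half, and $0$ elsewhere.

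\paragraph{The profile.} For each dyadic interval $I\subseteq\{0,\dots,K-1\}$, draw $\zeta_I$ uniformly and independently from $[1,\gamma+1]$. Put
\[
p_t=2^{-\sum_{I\ni t}\zeta_I},\qquad\lambda_t=1/(p_1\cdots p_t).
\]
Then $B^{-1/10}\le p_t\le1/2$. We write $\lambda_v=\lambda_t$ for a cell or column $v$ of depth $t$.

\paragraph{Alive cells.} All the following choices are independent given the profile. Each cell $R$ draws a sign $\eps_R$, and its \emph{chosen half} is the one where $\eps_RH_R=1$. Each column of depth $t$ draws a step from $\Bx_t$, tosses a fair coin, and becomes a \emph{candidate} with probability $2p_t$. The steps of the columns containing a cell $R$ determine its visibility, its value $X_R$ and its reading $Y_R$.

The cell of depth $0$ is \emph{alive}. Let $R'$ be a cell in a column $C$ of a cell $R$. Then $R'$ is alive if $R$ is alive, $C$ is a candidate, and one of the following holds:
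\begin{itemize}
\item $R$ is visible and $R'$ lies in its chosen half;
\item $R$ is not visible and the coin of $C$ shows heads.
\end{itemize}
Given the profile and all the steps, each cell $R$ is alive with probability $1/\lambda_R$. Put
\[
z_R=\begin{cases}\eps_R\lambda_RY_R&\text{if $R$ is alive and visible,}\\0&\text{otherwise.}\end{cases}
\]

\paragraph{The input.} For a function $g$, let $\partial^*g$ be the function for which $(0,g)$ is a flow. Thus $\|\partial^*g\|\le\|g\|_1$. For each cell draw a standard Gaussian $n_R$, and a scale $\sigma_R=L^{-3}/U_R$ with $U_R$ uniform in $(0,1]$. The input is
\[
f=\sum_R(z_R+\sigma_Rn_R)\,\partial^*H_R .
\]

\begin{lemma}\label{l:gap}
There is $\rho=O(\Gamma^{k+1}\sqrt{MK})$ such that, with probability at least $0.95$ in each case, $\|f\|\le\rho N$ in world $0$ and $\|f\|\ge(K/8-\rho)N$ in world $1$.
\end{lemma}
\begin{proof}
Fix the profile. Write $f=f_{\rm noise}+f_{\rm walk}+\omega f_{\rm odd}$, where the last two terms come from the two summands of $Y_R=X_R+\omega o_t$.

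\paragraph{The noise.} There are at most $\Delta^2$ cells, so with probability $0.99$ every $U_R$ is at least $1/(100\Delta^2)$. Restricted to this event, $\|f_{\rm noise}\|$ has expectation at most $KNL^{-3}\ln(100\Delta^2)\le N$.

\paragraph{The walk.} This part of the argument holds in both worlds. Let $g_t=\sum_R\lambda_tX_R1_R$, summed over the alive cells of depth $t$. Let $g_t^+=g_t+\sum_R\eps_R\lambda_tX_RH_R$, summed over those that are also visible. Since $g_0=0$,
\[
f_{\rm walk}=\partial^*g^+_{K-1}-\sum_{t<K-1}\partial^*(g_{t+1}-g_t^+).
\]
The first term is controlled by $\E\|g_{K-1}^+\|_1=N\,\E|X_{K-1}|\le N\Gamma^{k+1}\sqrt{MK}$.

The function $g_{t+1}-g_t^+$ vanishes outside the alive cells of depth $t$. On such a cell $R$ it is a function $h$ of the horizontal coordinate, restricted to the chosen half if $R$ is visible. The function $h$ is constant on columns, and $|h|\le\Lambda:=2\lambda_{t+1}L^3$. Given all choices made at $R$ and its ancestors, its values on different columns are independent and have mean zero.

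Group the columns into windows of $\sqrt B$ columns, each window of width $a=b_t/\sqrt B$. In one window, $\partial^*(g_{t+1}-g_t^+)$ receives from $R$ a copy of $h$ and a copy of $-h$, on two rows at distance at most $b_t$. Move each copy to the end of its row, and then send the total vertically. The cost is at most $2\Lambda a^2+b_t|\sum h|$, and its expectation is at most $3\Lambda B^{-1/4}ab_t$. Since $R$ is alive with probability $1/\lambda_t$,
\[
\E\|\partial^*(g_{t+1}-g_t^+)\|\le6L^3B^{-1/4}N/p_{t+1}\le N/K .
\]
By Markov's inequality, $\|f_{\rm noise}+f_{\rm walk}\|\le\rho N$ with probability at least $0.97$.

\paragraph{The offset.} It remains to show that $\|f_{\rm odd}\|\ge KN/8$ with probability $0.99$. For an alive visible cell $R$ of depth $t\ge1$, let $s<t$ be the depth of its last visible ancestor, and put $\alpha_R=o_t-o_s$. Let $\pi_t=\sum_R\alpha_R\eps_RH_R$, summed over these cells.

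Consider the partial sum $\pi_1+\dots+\pi_t$. On an alive cell of depth $t+1$ it equals the parity of the depth of the last visible ancestor. When a point ceases to lie in an alive cell, the sum changes by at most $1$, and after that it is constant. So all partial sums lie in $[-1,2]$.

For a horizontal coordinate $x$, let $\delta_s(x)$ be its distance to the nearer endpoint of the horizontal side of the depth-$s$ cells containing it. Define
\[
\chi_t(x)=\min\Bigl(1,\ \min_{s\le t}\frac{\delta_s(x)}{Kb_s}\Bigr),\qquad
\phi(x,y)=\sum_{t\ge1}\chi_t(x)\sum_{y'<y}\pi_t(x,y'),
\]
with $\phi=0$ outside the cell of depth $0$. Since $\chi_t(x)$ is non-increasing in $t$, summation by parts gives $|\partial_2\phi|\le2$. The inner sum is at most $b_t$ in absolute value, and it changes with $x$ only between two coordinates where $\chi_t=0$. The function $\chi_t$ is $1/(Kb_t)$-Lipschitz. Hence $|\partial_1\phi|\le1$.

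If an odd time $t$ is visible, then so is $t-1$. Thus $\alpha_R=1$ at odd depths. The functions $H_R$ are orthogonal on every vertical line, so
\[
\langle f_{\rm odd},\phi\rangle=\sum_{t\text{ odd}}N'_t,\qquad
N'_t=\lambda_t\sum_{\substack{R\text{ of depth }t\\\text{alive, visible}}}\ \sum_{(x,y)\in R}\chi_t(x).
\]
Let $N_t\ge N_t'$ be $\lambda_t$ times the number of points in alive cells of depth $t$. We have $\chi_t=1$ outside a $2K^2/B$ fraction of the coordinates, so $\E(N_t-N_t')\le(1/500+2K^2/B)N$. Each alive cell $R$ of depth $t$ contributes to $N_{t+1}-N_t$ a sum of $B^2$ independent mean-zero terms, each bounded by $\lambda_{t+1}|R|/B^2$. So $\E|N_{t+1}-N_t|\le N/(p_{t+1}B)$.

Altogether $\E|N'_t-N|\le N/400$. By Markov's inequality, $\langle f_{\rm odd},\phi\rangle\ge KN/4$ with probability at least $0.99$.
\end{proof}

\subsection{From measurements to queries}

Fix any matrix $S$ with $m$ rows. We first show that $Sf$ reveals little beyond the values $z_R$ on a set of cells that does not depend on $z$. Put $q_0=200mL^3$ and $q=10^4L^6q_0^2$.

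\begin{lemma}\label{l:query}
With probability at least $0.99$ over $\sigma$, there are weights $\kappa_R\ge0$ with $\sum_R\kappa_R\le q$, depending only on $S$ and $\sigma$, with the following property. For any profile let $T=\{R:\lambda_R\kappa_R\ge1\}$. In either world, setting $z_R=0$ for all $R\notin T$ changes the conditional law of $Sf$ by at most $0.01$ in total variation.
\end{lemma}
\begin{proof}
Let $S_R=S\partial^*H_R$, and work in the span of these vectors. Given $\sigma$ and $z$, the sketch is Gaussian with mean $\sum_Rz_RS_R$ and covariance $\Sigma=\sum_R\sigma_R^2S_RS_R^T$. Let $\tau_R=\|\Sigma^{-1/2}S_R\|_2$, so that $\sum_R\sigma_R^2\tau_R^2\le m$. If $S_R\ne0$, then
\[
\tau_R^{-2}=\min\{x^T\Sigma x:\langle x,S_R\rangle=1\}=\sigma_R^2+a_R^2,
\]
where $a_R\ge0$ depends only on the other scales. Fix those scales, and let $a=\max(L^{-3},a_R)$. Then $\tau_R\le1/a$ always. With probability $L^{-3}/a$ we have $\sigma_R\ge a_R$, and then $\sigma_R^2\tau_R^2\ge1/2$. Hence $\E\tau_R\le2L^3\,\E[\sigma_R^2\tau_R^2]$, and $\sum_R\tau_R\le q_0$ with probability at least $0.99$.

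Put $\kappa_R=10^4L^6q_0\tau_R$. The variables $z_R$ are orthogonal: flipping $\eps_R$ negates $z_R$ and does not affect any other cell of the same or smaller depth. Also $\E z_R^2\le\lambda_RL^6$. Therefore
\[
\E\Bigl\|\Sigma^{-1/2}\sum_{R\notin T}z_RS_R\Bigr\|_2^2\le L^6\sum_{R\notin T}\lambda_R\tau_R^2\le10^{-4}.
\]
Translating a standard Gaussian by a vector changes its law by at most the length of that vector.
\end{proof}

\subsection{The queries see few scales}

\begin{lemma}\label{l:few}
Fix weights $\kappa_R\ge0$ with sum at most $q$. On average over the profile, the laws of $(z_R)_{R\in T}$ in the two worlds have total variation distance at most $0.01$.
\end{lemma}
\begin{proof}
Cells and columns form a tree under inclusion, with fewer than $2K$ levels. We count a node among its own ancestors. For a node $v$, let $\kappa(v)$ be the sum of $\kappa_R$ over the cells $R\subseteq v$, and put $\mu(v)=\lambda_v\kappa(v)$. Then $\sum_v\kappa(v)\le2Kq$. Let $Q=10^4\cdot16^jKq$, and note that $Q=2^{O(u)}$ independently of $C_1$.

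Call $v$ \emph{heavy} if $\mu(v)\ge1/Q$ and \emph{light} otherwise. Every $R\in T$ is heavy and satisfies $1/\lambda_R\le\kappa_R$. So, given that a cell $R$ is alive, the expected number of alive cells of $T$ inside it is at most $\mu(R)$.

\paragraph{Step 1: few heavy ancestors.} Let $T'$ consist of the cells of $T$ with at most $2j$ heavy ancestors. We show that, with probability at least $0.998$ over the profile and the process, no cell of $T\setminus T'$ is alive.

A node $v$ contains an alive cell with probability at most $2/\lambda_v$. So the probability that this happens for some $v$ with $\mu(v)>Q$ is at most $4Kq/Q$. If it does not happen, then every alive $R\in T\setminus T'$ has more than $2j$ ancestors with $1/Q\le\mu(v)\le Q$. Among them are $j$ nodes of distinct positive depths $t_1<\dots<t_j$.

Fix $R$ and these $j$ nodes, and put $t_0=0$. The values $\kappa(v)$ do not depend on the profile. So each difference $\log\lambda_{t_i}-\log\lambda_{t_{i-1}}$ must lie in a prescribed interval of length $4\log Q$. The interval $(t_{i-1},t_i]$ contains a dyadic interval $I$ with $|I|\ge(t_i-t_{i-1})/4$. The variable $\zeta_I$ enters the $i$-th difference with coefficient $|I|$, and enters no other difference. Thus all $j$ conditions hold with probability at most
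\[
\prod_{i=1}^j\frac{16\log Q}{\gamma\,(t_i-t_{i-1})}.
\]
There are two ancestors of each depth, so summing over the choice of nodes gives at most $(32(M+1)\log Q/\gamma)^j$. Given the profile, $R$ is an alive cell of $T$ with probability at most $\kappa_R$. The total failure probability is therefore at most
\[
4Kq/Q+q\bigl(32(M+1)\log Q/\gamma\bigr)^j\le0.002,
\]
provided $C_1$ is large enough, because $\gamma^j\ge2^{C_1u}$. From now on we fix the profile and consider only $(z_R)_{R\in T'}$.

\paragraph{Step 2: light nodes do not reveal visibility.} We modify the process at every light column $C$ of a light cell $R$. Its cells will now be alive exactly when $R$ is alive, $C$ is a candidate and the coin of $C$ shows heads, whether or not $R$ is visible. We make these changes one column at a time. They preserve the probability that any given cell is alive, even conditionally on the steps and on an ancestor being alive.

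Consider the change at $C$, and condition on everything except $\eps_R$ and the coin of $C$. Call a cell $R'$ in a column of $R$ \emph{productive} if its column is a candidate and, were $R'$ alive, some cell of $T'$ inside $R'$ would be alive. Since $R\notin T'$, the two remaining bits matter only through the set of productive cells that are alive.

The change has no effect if $R$ is not alive or $C$ has no productive cell. If $R$ has exactly one productive cell, then it is alive with probability $1/2$ under both rules. So the law changes by at most the probability that $R$ is alive and has two productive cells, one of them in $C$. Let $t$ be the depth of $C$. Counting pairs within $C$ and pairs in different columns bounds this probability by
\[
\frac1{\lambda_R}\cdot2p_t\,\mu(C)\bigl(\mu(C)+2\mu(R)\bigr)\le\frac{6\kappa(C)}Q .
\]
All the changes together cost at most $6Kq/Q\le0.001$ in each world.

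\paragraph{Step 3: reduction to the walk.} In the modified process, call a cell \emph{potential} if every column containing it is a candidate and every modified column containing it shows heads. Alive cells are potential, and being potential is independent of the steps and of the world. Let $\Tc_0$ be the tree of all ancestors of potential cells of $T'$.

A cell $R\in T'$ lies in at most $2j$ unmodified columns, so it is potential with probability at most $4^j/\lambda_R\le4^j\kappa_R$. Likewise, two cells $R,R'\in T'$ with lowest common ancestor $v$ are both potential with probability at most $16^j\lambda_v\kappa_R\kappa_{R'}$. So $\Tc_0$ branches at a light node with probability at most
\[
16^j\sum_{v\text{ light}}\mu(v)\kappa(v)\le16^j\cdot2Kq/Q .
\]
Also $\E|\Tc_0|\le4^j\cdot2Kq$. Hence, with probability at least $0.999$, the tree $\Tc_0$ has at most $Q$ nodes and branches only at heavy nodes. Fix all signs, coins and candidates so that this holds. We may assume that $\Tc_0$ is non-empty.

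Contract each cell of positive depth in $\Tc_0$ into its column, and call the result $\Tc$. The steps now form a walk on $\Tc$. Mark a node of $\Tc$ if it branches, or if it includes a cell of $\Tc_0$ that is heavy or has a heavy column in $\Tc_0$. All leaves are marked. The output of the walk determines which cells of $\Tc_0$ are alive, and hence determines $(z_R)_{R\in T'}$.

Consider the path to a leaf cell, which belongs to $T'$, and a marked node of depth $t$ on it. If $\Tc_0$ branches at the column or the cell of depth $t$ on this path, then that column or cell is heavy. Otherwise the mark is due to the cell of depth $t$ or the column of depth $t+1$ on this path being heavy. Each of the at most $2j$ heavy nodes on the path thus accounts for at most two marks. So the path has at most $k=4j$ marked nodes.

Lemma~\ref{l:walk} now bounds the distance between the two worlds by $3^{kM}Q\beta\le0.001$. The errors of the three steps add up to at most $2(0.002+0.001)+0.001+0.001<0.01$.
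\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:lower}]
By Lemmas~\ref{l:query} and~\ref{l:few}, for every matrix $S$ with $m$ rows, the laws of $Sf$ in the two worlds have total variation distance at most $0.04$. The input distributions do not depend on $S$. So the same bound holds for the pair $(S,Sf)$ when $S$ is random.

Suppose that $D\rho<K/8-\rho$. By Lemma~\ref{l:gap}, comparing the estimate with $D\rho N$ identifies each world with probability at least $0.95\cdot2/3>0.63$. This needs total variation distance at least $0.26$, a contradiction. Hence
\[
2D\ge D+1\ge\frac K{8\rho}=\Omega\Bigl(\frac{\sqrt K}{\Gamma^{k+1}\sqrt M}\Bigr)=\frac{\sqrt L}{2^{O(\sqrt{u\log u})}} .
\]

Finally, suppose that the estimator is given the sketches of two probability distributions. Let $\nu$ be uniform on $[\Delta]^2$, and use the pair $\nu+\eps f$ and $\nu$. Here $\eps>0$ is fixed and so small that $\nu+\eps f\ge0$ with probability $0.99$ in both worlds. The same argument then applies.
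\end{proof}

\appendix
\section{Proofs from Section~\ref{s:upper}}\label{s:proofs}

\begin{proof}[Proof of Lemma~\ref{l:sum}]
Dividing $F$ and $\eps$ by $\Lambda$, we may assume that $\Lambda=1$. Let $W=\|z\|_1$, which we may take to be positive. Let $A$ be a sufficiently large constant power of $\log(2p)/\eps$. A separate $\ell_1$ sketch provides a number $T\in[AW,2AW]$ with probability $0.99$, and we condition on its value.

Fix a Lipschitz function $g$ supported on $[1,2]$ with $\int g(s)\,ds/s=1$. Put
\[
G(y)=F(y)\,g(\|y\|_1/T).
\]
Then $G$ is $O(1)$-Lipschitz, $|G|=O(T)$, and $G(y)=0$ when $\|y\|_1\le T$.

Let $u_1,\dots,u_p$ be pairwise independent and uniform in $(0,1]$. Put $y_i=z_i/u_i$ and $y=\sum_iy_i$. Homogeneity and the substitution $s=\|z_i\|_1/(u_iT)$ give $\E G(y_i)=F(z_i)$.

Call $i$ \emph{large} if $\|y_i\|_1\ge A^{3/4}W$. Let $\beta$ be the number of large indices, and let $\sigma$ be the sum of $\|y_i\|_1$ over the other indices. Considering the cases $\beta=0$, $\beta=1$ and $\beta\ge2$ shows that
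\[
\Bigl|G(y)-\sum_iG(y_i)\Bigr|=O\bigl(\sigma^2/T+\beta\sigma+T\beta(\beta-1)\bigr).
\]
Direct integration gives $\E\beta=A^{-3/4}$ and
\[
\E\sigma\le\sum_i\|z_i\|_1\ln\frac{AW}{\|z_i\|_1}\le W\ln(pA).
\]
By pairwise independence,
\[
\E\sigma^2\le(\E\sigma)^2+A^{3/4}W^2,\qquad\E[\beta\sigma]\le A^{-3/4}\E\sigma,\qquad\E[\beta(\beta-1)]\le A^{-3/2}.
\]
Hence $|\E G(y)-F^\Sigma(z)|=O(WA^{-1/4}\ln^2(pA))\le\eps W/3$.

The vector $y$ is a linear image of $z$ that does not depend on $T$. Estimates of $F(y)$ and $\|y\|_1$ within $\|y\|_1/A^2$ determine $G(y)$ within $O(T/A^2)\le\eps W/3$. By Chebyshev's inequality, the average of $A^3$ independent copies of $G(y)$ is within $\eps W/3$ of its mean with probability $0.9$. Amplify each of the $2A^3$ estimates so that all succeed with probability $0.9$. This proves the lemma with $P=A^{O(1)}$.
\end{proof}

\begin{proof}[Streaming implementation of Theorem~\ref{t:upper}]
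Let $f$ be the difference of the multiplicity vectors of the two multisets. Unroll the $r$ applications of Lemma~\ref{l:sum}. The estimator then needs $L^{O(1)}$ linear forms in $f$, and $L^{O(1)}$ estimates of $\ell_1$ norms of linear images of $f$, each with relative error $L^{-O(1)}$. These images have dimension $\Delta^{O(1)}$. Their coefficients can be computed in polylogarithmic space from the shift and the variables $u_i$.

For each family $(u_i)$, generate the first $CL$ bits of the $u_i$ by a pairwise independent hash function, where $C$ is a large constant. For the analysis, complete them by independent random bits. With probability $1-o(1)$, every $u_i$ in every family exceeds $\Delta^{-C/4}$. The stored bits then give $1/u_i$ within $\Delta^{-1}$, as a multiple of $\Delta^{-2}$. Using these values moves $y$ by at most $W/\Delta$, which is negligible because $G$ is $O(1)$-Lipschitz.

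All coefficients are now rationals with numerators $\Delta^{O(1)}$ and a common denominator $\Delta^{O(1)}$. We store the linear forms exactly, and run the streaming $\ell_1$ algorithm of~\cite{Ind06} on each image. The total space is $\log^{O(1)}(N\Delta)$ bits.
\end{proof}

\end{document}
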